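# Interacting fermions with a weak link: the Kane–Fisher dichotomy and the boundary exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

Kane and Fisher predicted that a single impurity cuts a repulsive one-dimensional Fermi gas at large distances, and disappears from an attractive one. For lattice fermions this prediction has rested on bosonization, approximate renormalization flows and numerics. The difficulty is that the impurity travels from one fixed point to another, and does not stay small. We prove the prediction for half-filled spinless fermions with a weak finite-range interaction, in general non-integrable, and a link of arbitrary strength. The persistent current and the low-energy correlations approach those of the open chain in the repulsive case, and those of the uniform ring in the attractive case. We also compute the crossover between the two regimes, and we prove that the open chain has an anomalous boundary exponent. No boundary counterterm is used.

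## 1 Introduction

### 1.1 Motivations

**Impurities in a Luttinger liquid.** A free fermion crosses a barrier with a probability that depends continuously on the barrier. Kane and Fisher [KF] argued that any interaction destroys this picture: at low energy the transmission becomes zero if the interaction is repulsive, and one if it is attractive. Eggert and Affleck [EA] reached the same conclusion for a weak link in a spin chain. Matveev, Yue and Glazman [MYG] derived a flow equation for the transmission in the leading logarithmic approximation. The consequences for the persistent current of a ring were worked out in [GP] and tested numerically in [MS]. The repulsive fixed point is the open chain, whose boundary exponents were predicted in [EA, FG].

**Constructive Renormalization Group.** Translation invariant Luttinger liquids are well understood at weak coupling [BGPS, BM, GM]. Antinucci [A] considered an open chain and showed that boundary kernels gain one scaling dimension. The quadratic boundary terms remain marginal. They are cancelled in [A] by a nonlocal counterterm in the Hamiltonian, and its removal and the boundary exponents are left open. Boundaries were later controlled in perturbed Ising models [AGG, CGG], where the bulk interaction is irrelevant.

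By other methods, conformal invariance in domains is known for the six-vertex height function in a range of parameters [ADHLM]. For bosonic models of an impurity, the two phases were established far from the transition [FZ, G].

**Motivations of this paper.** To our knowledge, the dichotomy has not been proved for any interacting lattice fermion model. The expansions quoted above stay close to one boundary condition. Here we follow the boundary condition along its whole trajectory, from perfect transmission to perfect reflection or back.

### 1.2 The model and the main result

Let $L\in4\mathbb N$. The sites are $x\in\mathbb Z+\frac12$, and the fermionic operators satisfy $c^-_{x+L}=e^{i\Phi}c^-_x$. They describe a ring threaded by a flux $\Phi$. With $n_x=c_x^+c_x^-$ and $x$ running over one period, let
$$H=-\frac12\sum_x\tau_{x,x+1}\,(c^+_xc^-_{x+1}+\text{h.c.})+\lambda\sum_x\sum_{r\ge1}\tau_{x,x+r}\,v(r)\,(n_x-\tfrac12)(n_{x+r}-\tfrac12).$$
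Here $\tau_{x,y}=\tau\in[0,1]$ if the interval $(x,y)$ contains a multiple of $L$, and $\tau_{x,y}=1$ otherwise. Thus $\tau=1$ is the uniform ring and $\tau=0$ is the open chain. The potential $v$ is real, has finite support, and satisfies
$$a:=\frac2\pi\sum_{r\text{ odd}}v(r)>0 .$$
Nearest-neighbour $v$ gives the XXZ chain. We put
$$E_L(\tau,\Phi)=-\beta^{-1}\log\operatorname{Tr}e^{-\beta H},\qquad S_L(\tau)=L\,\big[E_L(\tau,\tfrac\pi2)-E_L(\tau,\pi)\big].$$
So $S_L$ is $L$ times the integral of the persistent current between the two fluxes. It vanishes for $\tau=0$.

**Theorem 1.1.** *There is $\lambda_0>0$ such that, for $0<|\lambda|\le\lambda_0$, there are exponents*
$$\alpha=a\lambda+O(\lambda^2),\qquad \alpha'=a|\lambda|+O(\lambda^2)$$
*for which (a)–(c) hold for large $L$. The bounds are uniform in $\beta\ge L$, and so hold in the ground state. The constants may depend on $\lambda$ and $\tau$.*

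*(a) If $\lambda>0$ and $0<\tau<1$, then $S_L(\tau)\asymp L^{-\alpha}$.*

*(b) If $\lambda<0$ and $0<\tau\le1$, then $S_L(\tau)=S_L(1)+O(L^{-\alpha'})$, and $S_L(1)\asymp1$.*

*(c) For either sign of $\lambda$, the two ends of the open chain satisfy*
$$-\langle c^+_{1/2}\,c^-_{L-1/2}\rangle\asymp L^{-1-\alpha}.$$

*(d) Let $\beta=\infty$ and $0<\tau<1$. If $\lambda\to0$ and $L\to\infty$ with $a\lambda\log L\to s\in\mathbb R$, then*
$$S_L(\tau)\to\frac1{2\pi}\Big(\frac{\pi^2}4-\theta^2\Big),\qquad \tan\theta=e^{s}\,\frac{1-\tau^2}{2\tau},\quad \theta\in(0,\tfrac\pi2).$$

In (d), $\cos\theta$ is the transmission amplitude predicted in [MYG].

The dichotomy also holds for correlations. Fix $\bar R>0$. For a Schwartz function $f$ on $\mathbb R^2$ with $\hat f$ supported in $|k|\le\bar R$, and for $\omega=\pm$, let
$$c^\pm_\omega(f)=L^{-3/2}\int_{\mathbb R}dx_0\sum_xf(x_0/L,x/L)\,e^{\pm i\omega\pi x/2}\,c^\pm_x(x_0).$$
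The imaginary-time fields are extended antiperiodically in $x_0$.

**Theorem 1.2.** *Let $\lambda_0$ be small, depending on $\bar R$, and let $\Phi\in\{\pi/2,\pi\}$. There is a field normalization $Z_L\asymp L^\zeta$, with $\zeta=O(\lambda^2)$, which does not depend on $\tau$ and has the following property. Let $\mathcal G_L(\tau)$ be $Z_L^m$ times a time-ordered correlation of $2m$ fields $c^\pm_\omega(f)$. Then $\mathcal G_L(\tau)$ is bounded and, uniformly in $\beta\geq L$,*
$$\mathcal G_L(\tau)=\mathcal G_L(0)+O(L^{-\alpha})\quad\text{if }\lambda>0,\ \tau<1,$$
$$\mathcal G_L(\tau)=\mathcal G_L(1)+O(L^{-\alpha'})\quad\text{if }\lambda<0,\ \tau>0.$$

The proof shows that, with this normalization, the two-point function is close to that of a free Dirac field with a barrier. In particular it is of order one.

### 1.3 The outline of the proof

**Multiscale decomposition.** We integrate momentum shells of large ratio $\gamma$ and regard one step as an analytic map on a Banach space, as in [GMR]. The bulk part converges to a line of fixed points. This is where we use the vanishing of the beta function [BM].

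**Presence of the link.** The cutoffs are translation invariant. They therefore do not depend on the boundary condition, and the mixing of scales pointed out in [A] does not arise. As in [A, AGG], we separate bulk and boundary kernels.

**The main idea.** We keep a barrier of arbitrary strength $w$ in the Gaussian measure, with a frequency dependence that one free step reproduces exactly. The only marginal boundary term is tangent to this family, so it can be absorbed into $w$. Everything else contracts. The resulting flow of $w$ is monotone in $\tau$, and its first order determines the limit.

Section 2 treats the bulk, and Section 3 treats the link and proves the theorems. Section 4 contains the conclusions. Two estimates are proved in the appendices.

The parameters are fixed in this order: the ratio $\gamma$, the size $R$ of the last box, the initial cutoff $\kappa$, and $\lambda_0$. We write $C_0$ for constants independent of all of them. The constants $C,c$ may depend on $\gamma$.

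## 2 Interacting fermions on the line

### 2.1 The determinant expansion

We use Grassmann fields $\psi^\pm_\omega(x)$ with $x=(x_0,x_1)\in\mathbb R^2$, and write $\xi=(x,\omega,\pm)$. An *interaction* is a series
$$X=\sum_{m\ge2}\int X_m(\xi_1,\dots,\xi_m)\,\psi(\xi_1)\cdots\psi(\xi_m).$$
Its kernels are antisymmetric and invariant under time translations, and they contain as many $\psi^+$ as $\psi^-$.

For a finite set of points, let $d$ be its extent in time plus its extent in space. Let $d^\partial$ be the same quantity after adding $0$ to the space coordinates. We define
$$\|X\|_\rho=\sum_m\rho^m\sup_{\xi_1}\int|X_m|(1+d)^{10},\qquad \|X\|^\partial_\rho=\sum_m\rho^m\int|X_m|(1+d^\partial)^{10}.$$
The first integral is over $\xi_2,\dots,\xi_m$. The second is over all variables except one time.

Let $P_\Gamma$ be the Gaussian integration with $\langle\psi^-\psi^+\rangle=\Gamma$, and let $\|\Gamma\|$ be the first norm of $\Gamma$ as a two-leg kernel. We say that $\Gamma$ has *determinant bound* $\rho_0$ if
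$$\big|\det\big(\langle u_i,u'_j\rangle\,\Gamma(\xi_i,\xi'_j)\big)_{i,j\le n}\big|\le\rho_0^{2n}$$
for all unit vectors $u_i,u_j'$. By Gram's inequality, one can take $\rho_0^2$ to be a constant times the total mass of the Fourier transform of $\Gamma$.

Let $W_\Gamma(X)$ be $\log\int P_\Gamma(d\zeta)\,e^{X(\psi+\zeta)}$ without its constant term, and let $W^{(k)}_\Gamma(X)$ be its part of order $k$ in $X$.

**Lemma 2.1.** *One has*
$$\|W^{(k)}_\Gamma(X)\|_\rho\le(C_0\|\Gamma\|)^{k-1}\,\|X\|^k_{\rho+\rho_0+2}.$$
*If one copy of $X$ is replaced by $U$, the same bound holds with $\|\cdot\|^\partial$ on the left and for $U$. On a torus it holds without weights, and it also bounds the constant term divided by the volume.*

*Proof.* The Battle–Brydges–Federbush formula [GM] writes $k!\,W^{(k)}_\Gamma$ as a sum over trees on $k$ vertices. Each tree line carries $\Gamma$. The other contracted fields form a determinant of the above type, averaged with a probability measure.

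The weights are submultiplicative along the tree. Integrate from the leaves towards the fixed leg, or towards $U$. For $k\ge2$ there are $(k-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. A vertex with $m$ legs therefore contributes
$$\sum_{j} j\binom mj(\rho+\rho_0)^{m-j}\le(\rho+\rho_0+2)^m.$$
For $k=1$ the claim follows directly from the determinant bound. ∎

All the infrared covariances below have a common determinant bound $\rho_0$, independent of the parameters. From now on $\rho=\rho_0+4$, and we omit it from the norms.

### 2.2 Localization and single-scale integration

Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Fix a radial $\varphi$ such that $\hat\varphi$ is smooth, equal to $1$ for $|k|\le2$ and to $0$ for $|k|\ge3$. We write $\varphi\psi$ for the convolution. The reference covariance is
$$\hat G=\chi/D,\qquad D_\omega(k)=-ik_0+\omega k_1 .$$

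Let $\gamma\equiv1 \pmod 4$ be a large integer and let $\kappa<1/4$. Particle-hole exchange, reflection and translation by one site act as follows:

- (C) $\psi^-_\omega\to-i\omega\psi^+_\omega$ and $\psi^+_\omega\to i\omega\psi^-_\omega$;
- (P) $\psi^\pm_\omega(x_0,x_1)\to\psi^\pm_{-\omega}(x_0,-x_1)$;
- (T$_\kappa$) $\psi^\pm_\omega(x_0,x_1)\to\mp i\omega\,\psi^\pm_\omega(x_0,x_1+\kappa)$.

Complex conjugation of the kernels combined with $\omega\to-\omega$ is preserved by all our operations. It makes the running couplings real when the parameters are real.

Let $\mathcal B$ be the space of interactions with $\|V\|<\infty$ that have these three symmetries, and whose Fourier transforms are supported in $|k|\le3$ in every leg.

A kernel with at most four legs carries a total spatial momentum of at most $12<\pi/\kappa$. By (T$_\kappa$) it is thus invariant under all translations, and the quadratic kernel is diagonal in $\omega$. By (C) the quadratic kernel is odd in $k$. Using (P) and antisymmetry, we can write uniquely
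$$V=-z\mathcal A-\delta\mathcal D-l\,\mathcal O+V_{\rm irr}.$$
Here $\mathcal A$ and $\mathcal D$ are the quadratic forms in $\varphi\psi$ with symbols $D$ and $\omega k_1$, and $\mathcal O$ is $\int\psi^+_+\psi^-_+\psi^+_-\psi^-_-$ evaluated on $\varphi\psi$. The quadratic kernel of $V_{\rm irr}$ vanishes at $k=0$ together with its gradient, and its quartic kernel vanishes at zero momenta.

We move $z\mathcal A$ into the measure, integrate one shell, and rescale. With
$$\hat\Gamma_z(k)=\frac1{D(k)}\Big[\frac{\chi(k)}{1+z\chi(k)}-\frac{\chi(\gamma k)}{1+z}\Big],\qquad (s_z\psi)(x)=\frac{(\varphi\psi)(x/\gamma)}{\sqrt{\gamma(1+z)}},$$
the measure $P_G\,e^{V}$ is mapped to $P_G\,e^{\mathcal R(V)}$, up to a constant, where
$$\mathcal R(V)=W_{\Gamma_z}(V+z\mathcal A)\circ s_z .$$

**Lemma 2.2.** *For large $\gamma$, the map $\mathcal R$ is analytic near $0$ in $\mathcal B$. There is a splitting $\mathcal B=\operatorname{span}(\mathcal O,\mathcal D)\oplus\mathcal B_s$, invariant under $\mathcal R'(0)$. The map $\mathcal R'(0)$ is the identity on the first summand and, in an equivalent norm, has norm at most $1/2$ on the second.*

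*Proof.* Since $\int|\hat\Gamma_z|\le C_0$, Lemma 2.1 applies. Composition with $s_z$ multiplies the norm of an $m$-leg kernel by at most $C_0^m\gamma^{2-m/2}$. This gives analyticity. The image is invariant under (T$_{\kappa/\gamma}$), whose $\gamma$-th power is (T$_\kappa$), so it lies in $\mathcal B$.

The linear map $W^{(1)}_{\Gamma_0}$ has norm at most $1$ from $\|\cdot\|_\rho$ to $\|\cdot\|_1$. Since $\Gamma_0(0)=0$, the map $\mathcal R'(0)$ fixes $\mathcal O$ and $\mathcal D$. It annihilates $\mathcal A$.

On an irrelevant part, composition with $s_0$ has norm at most $C_0/\gamma$ from $\|\cdot\|_1$ to $\|\cdot\|_\rho$. For $m\ge6$ this follows from scaling. For $m=4$ and $m=2$, expand the factors $\varphi$ about the position of the first leg. The vanishing moments gain $\gamma^{-1}$ and $\gamma^{-2}$ respectively. Modulo $\operatorname{span}(\mathcal O,\mathcal D)$, the spectral radius of $\mathcal R'(0)$ is therefore at most $C_0/\gamma$. ∎

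### 2.3 Flow of the running coupling constants

The orbit of $-\lambda\mathcal O$ is the infinite-volume flow of the reference model of [BM], with the same cutoffs, localization and dressing. The convolution with $\varphi$ does not affect it, because $\hat\varphi=1$ on the support of $\chi$. We use the following result.

**Theorem 2.3** (Benfatto–Mastropietro; [BM], Theorem 3.1 and (3.2)). *Fix $\gamma$. For real small $\lambda$, the running quartic coupling of the reference model is $\lambda+O(\lambda^2)$, uniformly in the scale.*

Write $V=(\mu,Y)$, where $\mu\in\mathbb C^2$ are the coordinates along $-\mathcal O$ and $-\mathcal D$, and $Y\in\mathcal B_s$.

**Proposition 2.4.** *There is an analytic family of fixed points $V_*(g)=-g\mathcal O+O(g^2)$. For small $g$ and $Y_0$ there is a locally unique*
$$\mu_0=(g,0)+O\big((|g|+\|Y_0\|)^2\big),$$
*analytic in $(g,Y_0)$, such that the orbit of $(\mu_0,Y_0)$ satisfies*
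$$\|V_n-V_*(g)\|\le C\,(\|Y_0\|+|g|^2)\,(3/4)^n .$$

*Proof.* Consider the interactions invariant under all translations, and under a quarter turn combined with the phases $\psi^\pm_\omega\to e^{i\omega\pi/4}\psi^\pm_\omega$ that leave $G$ invariant. This subspace is preserved by $\mathcal R$. It contains $\mathcal O$ but not $\mathcal D$, so $\mu=(g,0)$ on it.

Denote the result of one step by a superscript $+$. The equation $Y^+=Y$ has an analytic solution $Y(g)=O(g^2)$. Let $\beta_*(g)$ be the value of $g^+-g$ at this solution. Suppose that $\beta_*(g)=b_mg^m+O(g^{m+1})$ with $b_m\neq0$.

Along the orbit of $-\lambda\mathcal O$, induction and Theorem 2.3 give $Y_n=O(\lambda^2)$ and $g_n=\lambda+O(\lambda^2)$. With $y_n=\|Y_n-Y(g_n)\|$ we then have
$$g_{n+1}-g_n=\beta_*(g_n)+O(\lambda)\,y_n,\qquad y_{n+1}\le\tfrac34y_n+C|\lambda|^{m+1}.$$
Hence $g_{n+1}-g_n=b_m\lambda^m(1+O(\lambda))$ for all large $n$. This contradicts the boundedness of $g_n$. So $\beta_*\equiv0$, and $V_*(g)=((g,0),Y(g))$ is a fixed point.

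The difference $V_n-V_*(g)$ evolves by $\mathcal R'(0)$ plus a map with small Lipschitz constant. Sum the equation for its $\mu$-component backwards from infinity, and the equation for its $Y$-component forwards from $n=0$. The resulting equation is an analytic contraction in the norm $\sup_n(4/3)^n\|V_n-V_*(g)\|$. ∎

## 3 Interacting fermions with a weak link

### 3.1 Single-scale integration and dressed theory

Let $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ act on the index $\omega$. We write $\Gamma(k_0,x_1)$ for the Fourier transform in time only. Define
$$m(k_0)=\int\frac{dk_1}{2\pi}\,\frac{(1-\chi(k))\,k_0}{k_0^2+k_1^2},\qquad Q_w(k_0)=w\sigma\,\big(1+i\,m(k_0)\,w\sigma\big)^{-1}.$$
The function $m$ is smooth and odd, and $|m|\le\frac12$. We take $w$ in $\Omega=\{|\operatorname{Re}w|<4,\ |\operatorname{Im}w|<\frac12\}$.

We regard $Q_w$ as a quadratic form in the fields on the line $x_1=0$. It is what remains of a point barrier $w\sigma$ after the momenta outside the cutoff are integrated. The transmission amplitude of this barrier is
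$$t(w)=\frac{4-w^2}{4+w^2}.$$

Let $\mathcal B^\partial$ be the space of (C)-invariant interactions with $\|U\|^\partial<\infty$ and with the same Fourier support as in $\mathcal B$. Convolving one leg with a reproducing kernel shows that $\|U\|\le C_0\|U\|^\partial$.

By (C), the integral of the quadratic kernel of $U$ over all variables but one time is a multiple of $\sigma$. We call this multiple $\operatorname{loc}U$. Note that $\operatorname{loc}(Q_w\circ\varphi)=w$.

A *state* is a triple $(V,w,U)$ with $V\in\mathcal B$, $U\in\mathcal B^\partial$ and $\operatorname{loc}U=0$. It represents the measure $P_G\,e^{-Q_w+V+U}$. Completing the square gives
$$\int P_\Gamma(d\zeta)\,e^{-Q(\psi+\zeta)}F(\psi+\zeta)=\det(1+\Gamma Q)\;e^{-T(\psi)}\int P_{\Gamma-\Gamma T\Gamma}(d\zeta)\,F(B\psi+\zeta),\tag{3.1}$$
where
$$T=Q(1+\Gamma Q)^{-1},\qquad B\psi^-=(1-\Gamma T)\psi^-,\qquad B\psi^+=\psi^+(1-T\Gamma).$$

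We apply this with $\Gamma=\Gamma_z$ and $Q=Q_w$. The new state is defined by $V^+=\mathcal R(V)$, by $\operatorname{loc}U^+=0$, and by
$$V^++U^+-Q_{w^+}\circ\varphi=W_{\Gamma_z-\Gamma_zT\Gamma_z}(V+z\mathcal A+U)\circ B\circ s_z-T\circ s_z.\tag{3.2}$$
Since $\Gamma_0(k_0,0)=i\,m(\gamma k_0)-i\,m(k_0)$, for $z=0$ we have
$$T(k_0)=Q_w(\gamma k_0).\tag{3.3}$$
Thus every $(0,w,0)$ is a fixed point.

### 3.2 Renormalized bounds

**Lemma 3.1.** *For large $\gamma$, (3.2) defines maps*
$$w^+=w+F_1(V,w,U),\qquad U^+=F_2(V,w,U),$$
*which are bounded and analytic for $w\in\Omega$ and small $V,U$. They vanish if $V=U=0$, and also if $w=0$ and $U=0$. Moreover $\|\partial_UF_2(0,w,0)\|\le\frac14$.*

*Proof.* **Propagators.** Put $\Gamma^\partial=-\Gamma_zT\Gamma_z$. By (3.3), $T$ is bounded by $C_0$ for small $z$. The Fourier transform of $\Gamma^\partial$ thus has mass at most
$$C_0\int_{|k_0|\le2}\log^2\frac4{|k_0|}\,dk_0 .$$
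This gives a determinant bound independent of $\gamma$.

**External legs.** For $|q|\le3$, let
$$\tilde\Gamma(q,s)=\Gamma_0(q/\gamma,\gamma s)=\int\frac{dk}{2\pi}\,e^{iks}\,\frac{\chi(q/\gamma,k/\gamma)-\chi(q,k)}{D(q,k)}.$$
We claim that, for all $j$ and $M$, with constants independent of $\gamma$,
$$|\partial_q^j\tilde\Gamma(q,s)|\le C_0(1+|s|)^{-M},\tag{3.4}$$
$$\big|\partial_q^j\big[\tilde\Gamma(q,s)-\tilde\Gamma(0,s)-i\,m(q)\big]\big|\le C_0\big(|s|^{1/2}+\gamma^{-1}\big).\tag{3.5}$$

The derivatives of order $j$ of the symbol are $O((1+|k|)^{-1-j})$. This proves (3.4), except for $j=0$ and $|s|\le1$. In that case we use that $\tilde\Gamma$ is the convolution of the bounded function $\int e^{iks}\,dk/(2\pi D)$ with a kernel of bounded $L^1$ norm.

For $j\ge1$, the same symbol bound shows that $\partial_q^j\tilde\Gamma$ is $\frac12$-Hölder in $s$. Since $\tilde\Gamma(q,0)=im(q)-im(q/\gamma)$, this gives (3.5) for $j\geq1$. The case $j=0$ follows by integrating from $q=0$.

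In rescaled variables, the kernel of $B\circ s_0$ on $\psi^-$ is $\gamma^{-1/2}$ times
$$K(q;s,y)=\varphi(q,s-y)-\tilde\Gamma(q,s)\,Q_w(q)\,\varphi(q,-y),$$
and similarly on $\psi^+$. By (3.4), the second term decays rapidly in $s$, in $y$ and in the time difference. Hence composition with $B\circ s_z$ multiplies the norm of an $m$-leg kernel by at most
$$C_0^m\gamma^{2-m/2}\ \text{ in }\|\cdot\|,\qquad C_0^m\gamma^{1-m/2}\ \text{ in }\|\cdot\|^\partial.\tag{3.6}$$

**Analyticity.** We check that the right side of (3.2), minus $V^+$, has finite norm $\|\cdot\|^\partial$. It consists of four contributions.

- The terms containing $U$ are bounded by Lemma 2.1.
- To bound the effect of $\Gamma^\partial$, interpolate along $\Gamma_z+s\Gamma^\partial$. The $s$-derivative of $W$ is obtained by contracting with $\Gamma^\partial$ either two legs of $W$, or one leg from each of two copies of $W$. The kernel $\Gamma^\partial(x,y)$ is a Schwartz function of $x_0-y_0$, $x_1$ and $y_1$. So this derivative is bounded in $\|\cdot\|_1^\partial$ in terms of $\|W\|_2$.
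- To bound the effect of $B$, replace the legs one at a time. The corrected leg is localized near $x_1=0$.
- The term $T\circ s_z$ is explicit.

These bounds are uniform for complex parameters, which proves analyticity. The two vanishing statements follow from (3.2) and (3.3).

**Contraction.** At $V=0$, the term linear in $U$ is $\bar U=W^{(1)}(U)\circ B\circ s_0$. By (3.6), its kernels with $m\ge4$ have total norm at most $C_0\gamma^{-1}\|U\|^\partial$.

For $m=2$, put $N(q)=(1+im(q)w\sigma)^{-1}$. Then
$$Q_w=w\sigma N,\qquad 1-imQ_w=N,\qquad \partial_wQ_w=N\sigma N.$$
By (3.5),
$$K(q;s,y)=\big(1-\tilde\Gamma(0,s)\,w\sigma\big)\,N(q)\,\varphi(q,-y)+O\big(|s|^{1/2}+\gamma^{-1}\big),$$
where the error is a Schwartz function of $(q,y)$ for $|s|\le 1$. The other leg has the same form, with the factors in reverse order.

Make this replacement in both legs, and set the time difference between them to zero. Consider a point of the old kernel with extent $d^\partial$. The error in the new weighted norm is at most $C_0\gamma^{-1/2}(1+d^\partial)^{10}$. For $d^\partial\le\gamma$ this follows from the last display. For $d^\partial>\gamma$, each term is separately bounded by $C_0(d^\partial/\gamma)^{10}$.

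Up to an error $C_0\gamma^{-1/2}\|U\|^\partial$, the quadratic part of $\bar U$ is therefore $N(q)\,A\,N(q)$ for a constant matrix $A$. Evaluating at $q=0$ shows that $A=(\operatorname{loc}\bar U)\,\sigma$, up to the same error. So
$$\big\|\bar U-(\operatorname{loc}\bar U)\;\partial_wQ_w\circ\varphi\big\|^\partial\le C_0\gamma^{-1/2}\|U\|^\partial .$$
The interaction on the left is exactly $\partial_UF_2(0,w,0)\,U$. ∎

### 3.3 Ultraviolet integration

We replace $H$ by $H/v_F$ and $\beta$ by $v_F\beta$, with $v_F$ near $1$ to be chosen. This only changes the unit of time.

The propagator of the free uniform chain is $\hat G^{\rm lat}=(-ik_0-v_F^{-1}\cos k_1)^{-1}$. Measuring momenta from the Fermi point $\omega\pi/2$, its inverse is $D+h$, where
$$h(k_1)=\omega\,(v_F^{-1}\sin k_1-k_1).$$
With $\chi_\kappa=\chi(\cdot/\kappa)$, we split
$$\hat G^{\rm lat}=\hat\Gamma_{\rm uv}+\sum_\omega\frac{\chi_\kappa}{D+\chi_\kappa h}.$$
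The symbol $\hat\Gamma_{\rm uv}$ is smooth and vanishes where $\chi_\kappa=1$. The second term is the covariance of
$$(s_{\rm uv}\psi)^\pm(x)=\kappa^{1/2}\sum_\omega e^{\mp i\omega\pi x_1/2}\,(\varphi\psi^\pm_\omega)(\kappa x)$$
under the normalized measure $P_G\,e^{-\mathcal H}$. Here $\mathcal H$ is the quadratic form in $\varphi\psi$ with symbol $\kappa^{-1}h(\kappa k_1)$.

The link adds the form $Q_{\rm uv}=\frac{1-\tau}{2v_F}\sigma$ on the two sites $\pm\frac12$. Let $T_{\rm uv}$ and $B_{\rm uv}$ be given by (3.1) with $\Gamma_{\rm uv}$ and $Q_{\rm uv}$. Let $\lambda\mathcal V$ be the interaction in $H/v_F$. The initial state is defined by
$$V_0+U_0-Q_{w_0}\circ\varphi=W_{\Gamma_{\rm uv}-\Gamma_{\rm uv}T_{\rm uv}\Gamma_{\rm uv}}(-\lambda\mathcal V)\circ B_{\rm uv}\circ s_{\rm uv}-T_{\rm uv}\circ s_{\rm uv}-\mathcal H .\tag{3.7}$$
Here $V_0$ is the value of the right side at $\tau=1$, and $\operatorname{loc}U_0=0$.

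**Lemma 3.2.** *Given a small $\varepsilon>0$, choose $\kappa$ small and then $\lambda_0$ small. For $|\lambda|\le\lambda_0$ there is $v_F=1+O(\lambda)$ such that $V_0$ is one of the initial data of Proposition 2.4, with*
$$g=2\pi a\lambda+O(\lambda^2),\qquad |g|\le\varepsilon,\qquad \|V_0\|\le\varepsilon .$$
*For $\tau\in[0,1]$, the quantities $U_0$ and $w_0-2\frac{1-\tau}{1+\tau}$, and their $\tau$-derivatives, have norm at most $\varepsilon$. They vanish at $\tau=1$.*

*Proof.* **The free case.** Let $\lambda=0$ and $v_F=1$. On the two sites of the link,
$$\Gamma_{\rm uv}(\kappa q)\to2i\,m(q)-\sigma\qquad\text{as }\kappa\to0,$$
smoothly for $|q|\le3$. Indeed, at $q=0$ the diagonal entries vanish by particle-hole symmetry. The off-diagonal entries tend to $-1$, because $\cos k_1\,\hat\Gamma_{\rm uv}(0,k_1)$ is bounded and equals $-1$ outside the cutoffs. The $q$-derivatives converge by dominated convergence, after rescaling the momenta by $\kappa$.

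It follows that $T_{\rm uv}(\kappa q)\to\frac12Q_w(q)$, with $w=2(1-\tau)/(1+\tau)$. In the same limit, the two fields on the link are $(e^{i\pi/4}+e^{-i\pi/4}\sigma)\psi$. This matrix is $\sqrt2$ times a unitary that commutes with $\sigma$. Hence $T_{\rm uv}\circ s_{\rm uv}\to Q_w\circ\varphi$, together with its $\tau$-derivative. Also $\mathcal H=O(\kappa^2)$.

The matrix $1+\Gamma_{\rm uv}(k_0)Q_{\rm uv}$ is invertible for every $k_0$. At $k_0=0$ this was just computed. For $k_0\ne0$ we use that, near a Fermi point,
$$\operatorname{Im}\hat\Gamma_{\rm uv}=\frac{k_0\,(1-\chi_\kappa)\,(|D|^2-\chi_\kappa h^2)}{|D+h|^2\,|D+\chi_\kappa h|^2}.$$
So $\Gamma_{\rm uv}(k_0)$ has a definite imaginary part, while $Q_{\rm uv}$ is Hermitian. At fixed $\kappa$, invertibility persists for complex $(v_F,\tau)$ near $\{1\}\times[0,1]$.

**The interaction.** By [PS], the time-ordered propagator $G^{\rm lat}$ has a determinant bound uniform in $L$ and $\beta$, and determinant bounds add under sums of covariances. The infrared covariance and $\Gamma_{\rm uv}T_{\rm uv}\Gamma_{\rm uv}$ have Fourier transforms of finite mass. Hence the covariance in (3.7) has a determinant bound. It also decays faster than any power.

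For these bounds we write $\mathcal V$ in normal order. Equivalently, $n_x-\frac12$ is represented by $\psi^+_x\psi^-_x$ with the symmetric equal-time contraction, which displays (C).

Lemma 2.1 and the argument for analyticity in Lemma 3.1 now show that the initial state is analytic in $(\lambda,v_F,\tau)$, on a domain that depends on $\kappa$. The bounds on $U_0$ and $w_0$ follow by continuity.

**The choice of $v_F$.** Proposition 2.4 imposes two equations on $(g,v_F)$. At $\lambda=0$ they are solved by $(0,1)$, since the orbit is then quadratic and irrelevant. At this point $\partial_{v_F}V_0=\mathcal D+O(\kappa^2)$. The implicit function theorem gives analytic functions $g(\lambda)$ and $v_F(\lambda)$.

To first order in $\lambda$ there are no kernels with six or more legs, and the shell covariances vanish at zero momentum. The quartic kernel at zero momenta is therefore the same on all scales. Evaluating $\mathcal V$ at the Fermi points gives
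$$g'(0)=2\sum_{r\ge1}v(r)\,\big(1-(-1)^r\big)=2\pi a .$$
∎

### 3.4 Flow of the barrier

Let $(V_n,w_n,U_n)$ be the orbit of the initial state. Only $w_n$ and $U_n$ depend on $\tau$. With all derivatives taken at $(0,w,0)$, define
$$u(w)=-(1-\partial_UF_2)^{-1}\,\partial_VF_2\,\mathcal O,\qquad b(w)=\partial_UF_1\,u(w)-\partial_VF_1\,\mathcal O .$$
The following formula is proved in Appendix A.

**Lemma 3.3.** *For real $w\in\Omega$,*
$$b(w)=\frac{\log\gamma}{2\pi}\;\frac{w\,(4-w^2)}{4+w^2}.$$

In particular $b'\ge c$ on $[0,\frac12]$, $b\ge c$ on $[\frac12,\frac74]$, and $b'\le-c$ on $[\frac32,\frac52]$. We put
$$e_n=g^2+\varepsilon\,(3/4)^n .$$

**Lemma 3.4.** *Suppose that $w_j(0)\le\frac52$ for $j\le n$. Then, for all $\tau\in[0,1]$,*
$$w_{n+1}=w_n+g\,b(w_n)+O(e_n),\tag{3.8}$$
$$\partial_\tau w_{n+1}=\big(1+g\,b'(w_n)+O(e_n)\big)\,\partial_\tau w_n,\tag{3.9}$$
$$\|U_n\|^\partial\le C\varepsilon,\qquad \|\partial_\tau U_n\|^\partial\le C\varepsilon\,|\partial_\tau w_n| .\tag{3.10}$$
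*Moreover $\partial_\tau w_{n+1}<0$, and $0=w_{n+1}(1)\le w_{n+1}(\tau)\le w_{n+1}(0)$.*

*Proof.* We have $\|V_n+g\mathcal O\|\le Ce_n$. Use the variable $\tilde U=U-g\,u(w)$. In the region $\|\tilde U\|^\partial\le Me_n$, Taylor's formula gives
$$w^+=w+g\,b(w)+\partial_UF_1\,\tilde U+O(e_n),\qquad \tilde U^+=\partial_UF_2\,\tilde U+O(e_n).$$
For small $\varepsilon$ the constants do not depend on $M$. Since $\|\partial_UF_2\|\le\frac14$ and $e_{n+1}\ge\frac34e_n$, the region is invariant for large $M$. This proves (3.8).

The remainders are analytic in $w$. By Cauchy's estimate, the Jacobian of the step in the variables $(w,\tilde U)$ has the form
$$\begin{pmatrix}1+g\,b'(w)+O(e_n)&O(1)\\ O(e_n)&J\end{pmatrix},\qquad\|J\|\le\tfrac13 .\tag{3.11}$$
The cone $\|\partial_\tau\tilde U_n\|^\partial\le M'e_n|\partial_\tau w_n|$ is thus invariant for large $M'$. It contains the initial tangent vector, by Lemma 3.2. This proves (3.9) and (3.10).

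Finally $\partial_\tau w_0<0$, and $w_n(1)=0$ by Lemma 3.1. The orbits are therefore ordered in $\tau$, and they stay in the domain of the map by induction. ∎

**Lemma 3.5.** *Suppose that $g\neq0$ and $w_n(0)\in[\frac32,\frac52]$ for all $n$. Then $(w_n(0),U_n(0))$ converges geometrically. The ratio $\partial_\tau w_{n+1}/\partial_\tau w_n$ at $\tau=0$ converges geometrically to $\gamma^{-\alpha}$, where $\alpha=g/2\pi+O(g^2)$.*

*Proof.* Take $n$ so large that $e_n\le2g^2$. Put $\Delta_n=w_{n+1}-w_n$ and $A_n=\|\tilde U_{n+1}-\tilde U_n\|^\partial$. Consecutive steps differ by $O((3/4)^n)$ as maps. So (3.11) gives
$$|\Delta_{n+1}-\Lambda_n\Delta_n|\le CA_n+C(\tfrac34)^n,\qquad A_{n+1}\le\tfrac13A_n+Cg^2|\Delta_n|+C(\tfrac34)^n .$$
Here $0<\Lambda_n\le1-cg$ if $g>0$, and $\Lambda_n\ge1+c|g|$ if $g<0$.

Let $y_n=A_n/(8Cg^2)+C_g(3/4)^n$, with $C_g$ large depending on $g$. Then
$$y_{n+1}\le\tfrac45y_n+\tfrac18|\Delta_n|,\qquad|\Delta_{n+1}-\Lambda_n\Delta_n|\le C'g^2y_n .$$
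If $g>0$, then $\max(|\Delta_n|,y_n)$ decays geometrically. If $g<0$ and $|\Delta_n|\ge y_n$ for one large $n$, this inequality persists and $|\Delta_n|$ grows geometrically, which is impossible. Hence $|\Delta_n|<y_n$, and $y_n$ decays geometrically. In both cases the orbit converges geometrically.

By (3.11), the slope $\partial_\tau\tilde U_n/\partial_\tau w_n$ evolves by uniform contractions, and these converge geometrically. So the slope converges geometrically, and so does the ratio in the statement.

By (3.8), $b(w_\infty)=O(g)$, so $w_\infty=2+O(g)$. By (3.9), the limiting ratio is $1+g\,b'(2)+O(g^2)$, and $b'(2)=-\log\gamma/2\pi$. ∎

### 3.5 The finite ring

After $n$ steps, space-time is a torus with spatial period $R_n=\kappa L\gamma^{-n}$ and time period at least $R_n/2$. We stop at the index $N$ for which $R\le R_N<\gamma R$. Define
$$j(w)=\frac L\beta\sum_{k_0\in(2\mathbb Z+1)\pi/(v_F\beta)}\log\Big(1+\frac{t(w)}{\cosh(k_0L)}\Big).$$
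This function decreases on $[0,3]$, and $j(2)=0$. Uniformly in $\beta\ge L$, its derivative is bounded, and $j'\le-c$ on $[1,3]$.

**Proposition 3.6.** *Given $\eta>0$, choose $R$ large, then $\kappa$ small, and then $\lambda_0$ small. There is $L_0$, independent of $\lambda$, such that the following holds. If $L\ge L_0$ and $w_n(0)\le\frac52$ for $n\le N$, then for all $\tau\in[0,1]$ and $\beta\ge L$*
$$|S_L-j(w_N)|\le\eta,\qquad\big|\partial_\tau S_L-j'(w_N)\,\partial_\tau w_N\big|\le\eta\,|\partial_\tau w_N| .$$

*Proof.* **An exact formula.** Perform the steps (3.7) and (3.2) on the torus, but take $z_n$, $w_n$ and $w_{n+1}$ from the flow on the plane. Let $X_n$ be the resulting torus interaction, which plays the role of $V_n+U_n$. Then
$$\operatorname{Tr}e^{-\beta H}=Y\;\mathcal N_{\rm uv}\prod_{n<N}\mathcal N_n\int P_G\,e^{-Q_{w_N}+X_N}.\tag{3.12}$$
Here $Y$ is the partition function of the free uniform ring divided by $\prod_{k,\omega}(1+\chi_\kappa h/D)$. The factors $\mathcal N_{\rm uv}$ and $\mathcal N_n$ collect the Gaussian normalizations and the constant terms of each step.

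The first step is an identity of power series in $\lambda$, by Wick's rule, and both series converge. The later steps involve finitely many Grassmann variables.

For a function $A$ of the flux, write
$$[A]=\frac L\beta\Big(\log A\big|_{\Phi=\pi}-\log A\big|_{\Phi=\pi/2}\Big).$$
Thus $S_L=[\operatorname{Tr}e^{-\beta H}]$.

**Finite-size errors.** Write $X_n=(V_n+U_n)^{\rm per}+\Xi_n$, where the superscript denotes periodization. We measure $\Xi_n$ in the unweighted norm.

Appendix B shows that, if $\Xi_n=0$, then $\Xi_{n+1}=O(R_n^{-10})$ and $[\mathcal N_n]=O(R_n^{-8})$. The same holds for the first step, with constants depending on $\kappa$. By Lemma 2.1 and (3.6), the torus step is Lipschitz in $\Xi_n$ with constant $C_0\gamma$. Hence
$$\|\Xi_{n+1}\|\le C_0\gamma\,\|\Xi_n\|+CR_n^{-10},\qquad\big|[\mathcal N_n]\big|\le CR_n^2\,\|\Xi_n\|+CR_n^{-8}.\tag{3.13}$$
For $L\ge L_0$ we have $\|\Xi_0\|\le R_0^{-9}$. Since $R_{n+1}=R_n/\gamma$, induction gives $\|\Xi_n\|\le R_n^{-9}$ for $n\le N$.

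The bounds (3.13) hold for complex $(w_n,U_n,\Xi_n)$ in fixed neighbourhoods. By Cauchy's estimate and (3.10),
$$\|\partial_\tau\Xi_{n+1}\|\le C_0\gamma\,\|\partial_\tau\Xi_n\|+CR_n^{-9}\,|\partial_\tau w_n| .$$
By (3.9), $|\partial_\tau w_n|\le2|\partial_\tau w_{n+1}|$. It follows that $\|\partial_\tau\Xi_n\|\le CR_n^{-9}|\partial_\tau w_n|$.

Summing over $n$, the factors $\mathcal N_{\rm uv}$ and $\mathcal N_n$ contribute $O(R^{-7})$ to $S_L$, and $O(R^{-7})|\partial_\tau w_N|$ to $\partial_\tau S_L$.

**The factor $Y$.** This factor does not depend on $\tau$. Up to a constant, $\log Y$ is the sum over the momenta of a symbol that differs from $\sum_\omega\chi_\kappa\log|D_\omega|$ by a smooth function. The symbol $(1-\chi_\kappa)\log|D|$ is also smooth.

By Poisson summation in $k_1$, these smooth parts contribute $o(1)$ to $[Y]$ as $L\to\infty$. For each $k_0$, the product of $k_0^2+k_1^2$ over $k_1\in(2\pi\mathbb Z+\Phi)/L$ is proportional to $\cosh(k_0L)-\cos\Phi$. Therefore $[Y]=j(0)+o(1)$.

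**The last integration.** Put $w=w_N$ and $y=k_0R_N$. By Poisson summation, on the last torus
$$i\,m(k_0)+G_\omega(k_0,0)=d_\omega+O(R^{-M}),\qquad d_\omega=\tfrac12\cot\frac{\omega\Phi-iy}2,$$
for every $M$. With $\mathbf d=\operatorname{diag}(d_+,d_-)$, a computation gives
$$\det(1+w\,\mathbf d\,\sigma)=1+\frac{w^2}4\,\frac{\cosh y+\cos\Phi}{\cosh y-\cos\Phi}=\Big(1+\frac{w^2}4\Big)\frac{\cosh y-t(w)\cos\Phi}{\cosh y-\cos\Phi}.\tag{3.14}$$
Up to $O(R^{-M})$, the determinant of $1+GQ_w$ at frequency $k_0$ is (3.14) divided by a factor independent of $\Phi$. Hence
$$\Big[\int P_G\,e^{-Q_w}\Big]=j(w)-j(0)+O(R^{-M}),$$
and the same holds for the $w$-derivative.

For $\Phi\in\{\pi/2,\pi\}$ and $w\in\Omega$, (3.14) is bounded away from zero. So the covariance $G^w$ of the normalized measure $P_Ge^{-Q_w}$ has a uniform determinant bound, as in Lemma 3.1. All spatial momenta satisfy $|k_1|\ge\pi/(2R_N)$, so each $k_0$-derivative of $G^w$ costs at most a factor $CR$. Therefore $G^w$ has unweighted norm at most $CR^2$, uniformly in $\beta\ge L$.

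We have $\|X_N\|\le C(\varepsilon+R^{-9})$ and $\|\partial_\tau X_N\|\le C(\varepsilon+R^{-9})|\partial_\tau w_N|$. By Lemma 2.1 and Cauchy's estimate, the integral of $e^{X_N}$ contributes $O(R^2\varepsilon+R^{-7})$ to $S_L$. It contributes the same quantity times $|\partial_\tau w_N|$ to $\partial_\tau S_L$. Choose first $R$ and then $\varepsilon$. ∎

### 3.6 Proof of the main theorems

Fix a small $\eta$.

**The open chain stays at the reflecting fixed point.** We claim that $|w_n(0)-2|\le\frac1{10}$ for all $n$. For the finitely many $n$ below the stopping index of $L_0$, this follows from Lemma 3.2 and (3.8), after decreasing $\lambda_0$.

Every larger $n$ is the stopping index of some $L\in4\mathbb N$. If the claim holds before step $n$, then $w_n(0)\le\frac52$, and Proposition 3.6 applies. Since $S_L(0)=0$, we get $|j(w_n(0))|\le\eta$. This proves the claim at step $n$.

Thus Lemmas 3.4 and 3.5 and Proposition 3.6 hold on all scales. Note that $\gamma^N\asymp L$, and that $\alpha=a\lambda+O(\lambda^2)$ by Lemma 3.2.

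**Proof of Theorem 1.1(c).** Differentiating $H$ at $\tau=0$ gives
$$\partial_\tau S_L(0)=-L\,\langle c^+_{1/2}\,c^-_{L-1/2}\rangle .$$
By Proposition 3.6 and Lemma 3.5, the left side is positive and comparable to $|\partial_\tau w_N(0)|\asymp L^{-\alpha}$.

**Proof of (a).** Here $g>0$. Take $n$ so large that $e_n\le2g^2$. Since $\tau<1$, we have $w_n(\tau)>0$.

While $w_n(\tau)\le\frac12$, integrating (3.9) over $[\tau,1]$ gives $w_{n+1}(\tau)\ge(1+cg)\,w_n(\tau)$. While $w_n(\tau)\in[\frac12,\frac74]$, it increases by at least $cg$ per step, by (3.8). The steps are $O(g)$, so $w_n(\tau)\ge\frac32$ from some index on.

By monotonicity, all the orbits with $\tau'\in[0,\tau]$ then lie in $[\frac32,\frac52]$. By (3.9) and (3.10), they approach the orbit of the open chain geometrically, uniformly in $\tau'$. As in Lemma 3.5, their ratios $\partial_\tau w_{n+1}/\partial_\tau w_n$ converge geometrically to $\gamma^{-\alpha}$.

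Therefore $\partial_\tau S_L(\tau')\asymp|\partial_\tau w_N(\tau')|\asymp L^{-\alpha}$, uniformly on $[0,\tau]$. Integrate from $\tau'=0$.

**Proof of (b).** Here $g<0$, and again we take $n$ large. While $w_n(\tau)\ge\frac32$, the positive difference $w_n(0)-w_n(\tau)$ is multiplied by at least $1+c|g|$ at each step. On $[\frac12,\frac32]$, $w_n(\tau)$ decreases by at least $c|g|$ per step. Once it is below $\frac12$, it decays geometrically, by (3.9) integrated over $[\tau,1]$.

Using (3.9) once more, we get
$$w_N(\tau)=O\big((1+g\,b'(0)+Cg^2)^N\big)=O(L^{-\alpha'}),\qquad\alpha'=a|\lambda|+O(\lambda^2).$$
Proposition 3.6 gives $|S_L(1)-S_L(\tau)|\le C\,w_N(\tau)$ and $|S_L(1)-j(0)|\le\eta$.

**Proof of (d).** In this limit $gN\log\gamma/2\pi\to s$. By (3.8) and Gronwall's lemma, $w_N$ is within $O(\varepsilon)+o(1)$ of the solution at time $s$ of
$$\dot w=\frac{w\,(4-w^2)}{4+w^2},\qquad w(0)=2\,\frac{1-\tau}{1+\tau}.$$
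With $w=2\tan(\theta/2)$ we have $t(w)=\cos\theta$, and the equation becomes $\dot\theta=\sin\theta\cos\theta$. Its solution is the angle in the statement. At $\beta=\infty$,
$$j(w)=\frac{v_F}{2\pi}\int_{\mathbb R}\log\Big(1+\frac{\cos\theta}{\cosh y}\Big)\,dy=\frac{v_F}{2\pi}\Big(\frac{\pi^2}4-\theta^2\Big),$$
as one checks by differentiating in $\theta$. Since $v_F\to1$, and $\eta$ and $\varepsilon$ are arbitrary, (d) follows. ∎

**Proof of Theorem 1.2.** Take $R\ge2\bar R$. The test functions then have Fourier support where $\hat\Gamma_{\rm uv}$ and all the $\hat\Gamma_{z_n}$ with $n<N$ vanish. The source terms therefore pass unchanged through (3.1) at each step, apart from the rescaling.

The normalization is $Z_L=\prod_{n<N}(1+z_n)$. It does not depend on $\tau$. It satisfies $Z_L\asymp L^\zeta$, because $z_n$ converges geometrically to a limit of order $g^2$.

So $\mathcal G_L$ is a correlation of the last integral in (3.12). By a Gaussian shift, the truncated correlations are those of $G^{w_N}$, plus the kernels of $W_{G^{w_N}}(X_N)$ tested against $G^{w_N}$ applied to the sources. By Lemma 2.1 they are bounded analytic functions of $(w_N,X_N)$, and the correction to the two-point function is $O(R^3\|X_N\|)$.

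Hence $|\partial_\tau\mathcal G_L|=O(|\partial_\tau w_N|)$. Integrate over $[0,\tau]$ if $\lambda>0$ and over $[\tau,1]$ if $\lambda<0$, and use the bounds in the proofs of (a) and (b). ∎

## 4 Conclusion

### 4.1 Summary

At weak coupling, a link of any strength in a half-filled chain flows to one of two fixed points, selected by the sign of the interaction. The open chain is the reflecting one. It is constructed without a boundary counterterm, and its end-to-end correlation has an anomalous exponent. At half filling, this removes the counterterm of [A] and gives the boundary exponent left open there.

### 4.2 Outlook

Bosonization predicts $\alpha=K^{-1}-1$, where $K$ is the Luttinger parameter. We have proved that $\alpha$ exists and agrees with this value to first order in $\lambda$. We have not proved the exact identity, and we do not claim that $\alpha'$ is optimal.

Without particle-hole symmetry, the scattering phases are further marginal couplings, and their flow would have to be controlled. Real-time conductance is also outside the scope of this paper.

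## Appendix A. Proof of Lemma 3.3

Linearize the flow at $(0,w,0)$ in the direction $V=-\mathcal O$, and let $\delta w_n$ be the variation of $w$ after $n$ steps. The variation of $U$ tends to $u(w)$, so $\delta w_n/n\to b(w)$.

At first order $z=0$, and $n$ Gaussian integrations compose into a single one with ratio $\gamma^n$. Let $\Gamma$ be the shell covariance $\Gamma_0$ for this ratio, and let $T(k_0)=Q_w(\gamma^nk_0)$. The variation of $U$ has zero local part. Hence $\delta w_n$ is the local part of the term obtained by contracting two legs of $\mathcal O$:
$$\delta w_n\,\sigma=\int dx\;\big(1-w\sigma\,\Gamma(0,-x)\big)\,F(x)\,\big(1-\Gamma(0,x)\,w\sigma\big).$$
Here $x$ is the space coordinate, and
$$F=\Pi-\operatorname{tr}\Pi,\qquad\Pi(x)=-\int\frac{dk_0}{2\pi}\;\Gamma(k_0,x)\,T(k_0)\,\Gamma(k_0,-x).$$

The convolution argument used for (3.4), together with two integrations by parts, gives
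$$|\Gamma(k_0,x)|\le C_0\big(1+\max(|k_0|,\gamma^{-n})\,|x|\big)^{-2}.$$
Therefore $|F(x)|\le C_0(1+|x|)^{-1}(1+\gamma^{-n}|x|)^{-3}$. Only the range $1\ll|x|\ll\gamma^n$ contributes at order $n$.

In this range, with $k_0=q/|x|$,
$$\Gamma_\omega(k_0,x)\to i\operatorname{sgn}(q)\,\mathbf 1(\omega qx>0)\,e^{-|q|},\qquad\Gamma_\omega(0,x)\to\tfrac i2\,\omega\operatorname{sgn}x .$$
Also $m(\gamma^nk_0)\to\frac12\operatorname{sgn}q$, so the off-diagonal entries of $T$ tend to $r=w/(1+w^2/4)$. By dominated convergence,
$$|x|\,F(x)\to\frac{r\,\sigma}{4\pi}.$$
Both outer factors tend to $1+\frac w2\operatorname{sgn}(x)\,\sigma_2$, where $\sigma_2$ is the second Pauli matrix. Since $\sigma_2$ anticommutes with $\sigma$, the integrand is asymptotic to
$$\frac{r\,(1-w^2/4)}{4\pi|x|}\;\sigma .$$
Integrating over both signs of $x$ gives
$$\delta w_n=\frac{n\log\gamma}{2\pi}\;r\,\Big(1-\frac{w^2}4\Big)+o(n),$$
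which is the claim. ∎

## Appendix B. Comparison between the torus and the plane

We prove the bounds used before (3.13). Let $\ell=R_n$, and let the input of the torus step be $(V_n+U_n)^{\rm per}$. The periodization is well defined because $V_n$ is invariant under (T$_{\kappa\gamma^{-n}}$) and $L\in4\mathbb N$. Below, $M$ is arbitrary.

The torus covariance $\Gamma_z$ is a sum over images of the plane covariance, with phases given by the boundary conditions. Its value $\Gamma_z(k_0,0)$ differs from the plane value by $O(\ell^{-M})$, together with its $k_0$-derivatives. The same is then true of $T$. For large $\ell$, the determinant bounds and (3.6) persist, because the relevant Riemann sums are close to the integrals.

Compare the tree expansions of Lemma 2.1 on the torus and on the plane. Place the fixed leg in the strip $|x_1|\le\ell/2$, and lift each tree to the plane. There are three kinds of terms.

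1. Trees of extent $d\ge\ell/8$ contribute $O(\ell^{-10})$, on both sides, because of the weights.
2. Consider a remaining tree with a boundary vertex, line or leg attached to an image $x_1=j\ell$, $j\ne0$, of the link. That element has $d^\partial\ge\ell/4$ relative to its image. These trees also contribute $O(\ell^{-10})$. The same holds for such images in the periodization of $U^+$.
3. In all other trees the two expansions agree, except for $O(\ell^{-M})$ changes in $T$ and in the entries of the determinant. Interpolate between the two matrices and expand in cofactors. A determinant of size $p$ then changes by at most $p^2\,O(\ell^{-M})\,\rho_0^{2p-2}$. The factor $p^2$ is absorbed by replacing $\rho_0$ with $\rho_0+1$, which is allowed since the output is needed only in $\|\cdot\|_1$.

Summing over the trees gives $\Xi_{n+1}=O(\ell^{-10})$.

The same argument applies to the constant term, with one vertex fixed. Per unit volume, this term equals a quantity independent of $\Phi$, up to $O(\ell^{-10})$. The volume times $L/\beta$ is $v_F\ell^2$.

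The two Gaussian normalizations are $\prod(1+z\chi)$ and $\prod_{k_0}\det(1+\Gamma_zQ_w)$. Their dependence on $\Phi$ contributes $O(\ell^{-M})$, by Poisson summation in $k_1$. Hence $[\mathcal N_n]=O(\ell^{-8})$.

The ultraviolet step is treated in the same way. We use the rapid decay of $\Gamma_{\rm uv}$ and the determinant bounds from Lemma 3.2. There $\mathcal V$ is a polynomial, so no restriction on $\rho$ arises. All the bounds are uniform for complex parameters in the domains of Lemmas 3.1 and 3.2. ∎
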